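\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{mainstar}{Main Theorem$^*$}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\seg}[1]{\langle #1\rangle}

\title{Self-intersections in combinatorial topology: the local limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57M05, secondary 20F67, 60F05}
\keywords{closed curves, self-intersection, word length, local limit theorem, renewal process, U-statistic}

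\begin{document}

\begin{abstract}
Fix a compact orientable surface of negative Euler characteristic, with or without boundary, and any finite generating set of its fundamental group. We prove a local limit theorem for the self-intersection number of a random free homotopy class of word length $n$. The probability of each individual value is given by a Gaussian density of width of order $n^{3/2}$, with an error $O(n^{-2})$ that cannot be improved in general. This extends the central limit theorems of Chas and Lalley and of Wroten to all generating sets, and we obtain them with the rate $n^{-1/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact, connected, orientable surface of Euler characteristic $\chi<0$, and let $S=S^{-1}$ be a finite generating set of $\Gamma=\pi_1(\Sigma)$. A free homotopy class of oriented closed curves on $\Sigma$ is the same thing as a conjugacy class $\alpha$ of $\Gamma$. Its \emph{word length} $|\alpha|$ is the least length of a word in $S$ that represents it. Its \emph{self-intersection number} $N(\alpha)$ is the least number of double points of a generic curve in the class. We study the distribution of $N$ on the set $\F_n$ of classes of word length $n$.

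Histograms of $N$ computed by Chas \cite{chas} follow a Gaussian curve closely. Chas and Lalley \cite{CL} proved that if $\Sigma$ has boundary and $S$ is a standard set of free generators, then $(N-\kappa n^2)/n^{3/2}$ converges in distribution to a centered Gaussian of variance $\sigma^2$, where
\begin{equation}\label{eq:CL}
\kappa=\frac{\chi}{3(2\chi-1)},\qquad
\sigma^2=\frac{2\chi(2\chi^2-2\chi+1)}{45(2\chi-1)^2(\chi-1)}.
\end{equation}
Wroten \cite{wroten} proved a central limit theorem for closed surfaces, again with standard generators. For arbitrary $S$, the best result we know of is that of Aougab and Gaster \cite{AG}: for most elements of the ball of radius $n$, the number $N$ lies between two constant multiples of $n^2$. See \cite{lalley} for sampling by geometric length, and \cite{GTT} for the distribution of hyperbolic length on $\F_n$.

Two questions remain. Does the Gaussian law hold for all generators? And does it govern the individual bars of the histogram, or only sums of about $n^{3/2}$ consecutive bars? The following theorem answers both.

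\begin{main}
Let $\Sigma$ be a compact, connected, orientable surface of negative Euler characteristic, with or without boundary, and let $S$ be any finite symmetric generating set of $\pi_1(\Sigma)$. There are constants $\kappa>0$ and $\sigma>0$ such that the proportion of classes $\alpha\in\F_n$ with $N(\alpha)=k$ is
\begin{equation}\label{eq:main}
\frac{1}{\sqrt{2\pi}\,\sigma n^{3/2}}
\exp\Big\{-\frac{(k-\kappa n^2)^2}{2\sigma^2n^3}\Big\}+O(n^{-2}),
\end{equation}
uniformly in $k\in\Z$.
\end{main}

In the setting of \cite{CL} the constants are necessarily those of \eqref{eq:CL}, and \eqref{eq:main} is new there too. It implies, for instance, that for each $A$ and all large $n$ every integer within $An^{3/2}$ of $\kappa n^2$ is a value of $N$ on $\F_n$, and that $N$ is equidistributed modulo every fixed integer. On every surface there are generating sets for which the error in \eqref{eq:main} is not $o(n^{-2})$ (Remark~\ref{rem:sharp}).

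Here is the reason why neighboring values of $N$ are about equally likely. A long random curve often runs through a narrow corridor, makes a loop, and comes back through the same corridor. Reverse the direction of the loop. The picture is unchanged outside the corridor, while inside it two strands exchange their ends. So $N$ changes by $\pm(1+2B)$, where $B$ counts the strands lying between these two. Many such reversals can be made independently, and together they smooth the distribution of $N$ at all scales from $1$ to nearly $n^{3/2}$. They also force $\sigma>0$.

For this argument the reversals must preserve word length exactly, which is not evident for general $S$. We prove it by constructing a free semigroup that meets almost all conjugacy classes, on which the word length of a class is a function of an additive quantity (Proposition~\ref{prop:length}). The key step is an extremal argument modeled on Bowditch's approach to the unique product property \cite{bowditch}. A by-product is the formula $|\F_n|\sim Ce^{\beta n}/n$, where $\beta$ is the growth rate of $(\Gamma,S)$; compare the bounds in \cite{CK}. A different renewal structure, for random walks on surface groups, appears in \cite{HMM}. The treatment of $N$ as a U-statistic comes from \cite{CL,lalley}. The two devices by which we bound characteristic functions of quadratic polynomials are familiar from local limit theorems for subgraph counts \cite{berkowitz,SS}.

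The same estimates give a rate of convergence in the central limit theorem.

\begin{mainstar}
Let $\Sigma,S,\kappa,\sigma$ be as in the Main Theorem, and let $N_n$ be the self-intersection number of a uniformly random class in $\F_n$. Then
\[
\sup_{x}\Big|\PP\Big\{\frac{N_n-\kappa n^2}{\sigma n^{3/2}}\le x\Big\}
-\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-y^2/2}\,dy\Big|=O(n^{-1/2}).
\]
\end{mainstar}

\section{Combinatorics of Word Length and Self-Intersections}\label{sec:comb}

Give $\Sigma$ a hyperbolic metric with geodesic boundary. Then $\Gamma$ acts on the hyperbolic plane $\Hy$ by hyperbolic isometries, and cocompactly on the convex hull $\mathcal C$ of its limit set. Fix $o\in\mathcal C$, and measure distances on $\partial\Hy$ by angles at $o$. Write $|g|$ for the word length of $g\in\Gamma$, $[g]$ for its conjugacy class, and
\[
\lambda(g)=\lim_{k\to\infty}|g^k|/k
\]
for its stable length. The function $\lambda$ is invariant under conjugation and inversion, and $0<\lambda(g)\le|[g]|$ for $g\ne1$. The letters $C,c$ denote positive constants that may change from line to line. Standard facts (A1)--(A6) are collected in the Appendix.

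\subsection{Gates and blocks}

If $\Sigma$ is closed, choose a simple closed geodesic. Otherwise choose a simple geodesic arc orthogonal to the boundary at both ends. The complete geodesics containing its lifts are the \emph{walls}. They form a locally finite family, and no two share a point or an endpoint. Let $T$ be the dual tree, which has an edge for each wall. Some nontrivial element of $\Gamma$ fixes a vertex of $T$, since the cut surface has a component that is not simply connected.

A \emph{gate} is a finite oriented segment $G$ of $T$ with at least two edges. Let $I^-(G)$ and $I^+(G)$ be the closed arcs of $\partial\Hy$ behind its first wall and beyond its last wall. Both contain limit points in their interiors. An oriented geodesic \emph{passes} $G$ if it crosses the walls of $G$ in order. We use two simple facts repeatedly.
\begin{itemize}
\item Only the identity maps a gate to itself or to its reverse, since such an element fixes the midpoint of the common perpendicular of the extreme walls.
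\item If two gates have the same first oriented edge and neither is an initial part of the other, then their arcs $I^+$ are disjoint.
\end{itemize}

Fix a gate $G$, and write $I^\pm=I^\pm(G)$, $G^+=G$, and $G^-$ for the reverse of $G$. For signs $\eps,\eps'$, let $\M_{\eps\eps'}=\M_{\eps\eps'}(G)$ be the set of $g\ne1$ for which some oriented segment $\seg g$ of $T$ begins with $G^\eps$ and ends with $gG^{\eps'}$. Concatenating and reversing segments gives
\[
\M_{\eps\eps'}\M_{\eps'\eps''}\subset\M_{\eps\eps''},\qquad
\M_{\eps\eps'}^{-1}=\M_{-\eps',-\eps}.
\]
In particular $\M=\M_{++}$ is a semigroup. Its indecomposable elements are called \emph{blocks}, and $\A$ denotes the set of blocks.

Let $\partial^\pm g$ be the endpoint of the ray from $o$ through $g^{\pm1}o$. When $|g|$ is large, $g$ maps the complement of a small arc about $\partial^-g$ into a small arc about $\partial^+g$.

\begin{lemma}\label{lem:gate}
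For every gate the following hold.
\begin{enumerate}[(a)]
\item If $g$ maps the closure of $\partial\Hy\setminus I^{-\eps'}$ into the interior of $I^\eps$, then $g\in\M_{\eps\eps'}$. There is a finite set $\Gamma_1$ such that $\Gamma_1g\Gamma_1$ meets each $\M_{\eps\eps'}$, for every $g\in\Gamma$.
\item If $g\in\M_{\eps\eps'}$ and $g'\in\M_{\eps'\eps''}$, then $|gg'|\ge|g|+|g'|-C$. Hence $\lambda(g)\ge|g|-C$ on $\M$.
\item The semigroup $\M$ is free on $\A$. A conjugacy class meets $\M$ if and only if its axes pass translates of $G$. These classes correspond bijectively to cyclic words in $\A$, and the primitive ones to the cyclic words that are not proper powers.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The hypothesis says that $gG^{\eps'}$ lies beyond $G^\eps$ and points away from it. For the second assertion, choose $f_1,f_2\in\Gamma$ with attracting points inside $I^\eps$ and distinct repelling points. Choose $f_1',f_2'$ with repelling points inside $I^{-\eps'}$ and distinct attracting points. Replace all four by high powers. If $|g|$ is large, one of the two small arcs $f_j'(\partial\Hy\setminus I^{-\eps'})$ is far from $\partial^-g$. Its image under $g$ is far from the repelling point of some $f_i$, so $f_igf_j'\in\M_{\eps\eps'}$. The finitely many remaining $g$ are first multiplied by a fixed long element.

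(b) The points $g^{-1}o$ and $g'o$ are within bounded distance of the half-planes at opposite ends of $G$. Every segment joining these half-planes comes within bounded distance of $o$. Now use (A1).

(c) The factorizations $g=g'g''$ in $\M$ correspond to the translates $g'G$ contained in $\seg g$, with the same orientation, other than $G$ and $gG$. This gives unique factorization into blocks. Moreover $x^{-1}gx\in\M$ if and only if the axis of $g$ passes $xG$. The remaining assertions follow.
\end{proof}

By (a), $\M$ has exponential growth, so there are at least two blocks.

\subsection{Additivity of length}

Stable lengths in a hyperbolic group are rational with bounded denominators \cite{gromov}. We need more precise information.

\begin{proposition}\label{prop:length}
There are a gate $G$ and an integer $m\ge1$ with the following properties.
\begin{enumerate}[(a)]
\item The function $\ell=m\lambda$ is additive on $\M$. Its values there are positive integers with greatest common divisor $1$.
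\item There is a function $\phi:\Z\to\Z$ with $\phi(j+m)=\phi(j)+1$ such that $|[g]|=\phi(\ell(g))$ for all $g\in\M$.
\item If $U\in\M_{+-}$ and $V\in\M_{-+}$, then $\ell(U^{-1}V)=\ell(UV)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Distance matrices.} Start with any gate $G_0$, with semigroup $\M_0$. Let $B$ be a large ball about $1$ in $\Gamma$, and define
\[
\Phi(g)_{xy}=|x^{-1}gy|\qquad(x,y\in B).
\]
We multiply such matrices by the rule $(XY)_{xy}=\min_z(X_{xz}+Y_{zy})$, which is monotone in each factor. We write $X+k$ for the result of adding $k$ to all entries.

Let $\M_0'$ consist of the products of at least $k_*$ blocks of $\M_0$, where $k_*$ is large in terms of $B$. If $g,g'\in\M_0'$ and $x,y\in B$, then by Lemma~\ref{lem:gate}(b) and hyperbolicity every word geodesic from $x$ to $gg'y$ comes within a distance of $g$ that does not depend on $B$. So if $B$ is large enough the geodesic meets $gB$. Together with (A2), this gives
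\begin{equation}\label{eq:Phi}
\Phi(gg')=\Phi(g)\Phi(g'),\qquad |[g]|=\min_x\Phi(g)_{xx}\qquad(g,g'\in\M_0').
\end{equation}

The entries of $\Phi(g)$ are within a constant of $|g|$. Thus $\Phi(\M_0')$ is a finite semigroup modulo addition of integers. By (A4) there is $e\in\M_0'$ such that
\[
Q=\{\Phi(ege)+k:\ g\in\M_0',\ k\in\Z\}
\]
is a group, with identity $E\in\Phi(e)+\Z$. The subgroup $E+\Z$ is central and has finite index $d$. By (A4) again, the formula $X^d=E+d\lambda(X)$ defines a homomorphism $\lambda:Q\to\frac1d\Z$. Taking powers shows that $\lambda(\Phi(g))=\lambda(g)$ whenever $g\in\M_0'$ and $\Phi(g)\in Q$.

\emph{Step 2: The gate.} Take distinct blocks $a,b$ of $\M_0$, and put $W_-=a^kbe$ and $W_+=eab^k$ with $k$ large. Two occurrences of the word $W_-W_+$ cannot overlap, because it ends with $b$ and contains $a^k$ only at its start. Let $G$ be the segment from $W_-^{-1}G_0$ to $W_+G_0$. Its semigroup is then
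\[
\M=\{W_+gW_-:\ g\in\M_0\cup\{1\}\}.
\]
Hence $\Phi(\M)\subset Q$, and $\lambda$ is additive on $\M$. Taking $g\in e\M_0'e$ shows that $\Phi(\M)$ meets every coset of $E+\Z$. Let $\eta\Z$, with $\eta>0$, be the group generated by $\lambda(\M)$. We will prove:
\begin{equation}\label{eq:claim}
\text{if $X\in Q$ and $0\le\lambda(X)<\eta$, then $X=E$.}
\end{equation}

\emph{Step 3: Exchanging halves of geodesics.} Fix $X$ as in \eqref{eq:claim}, and fix $x\in B$ with $E_{xx}=0$. In this step and the next we show that $X_{xx}\le0$.

Choose $p_0,p_1\in\M$ with $\Phi(p_0)=E+k_0$ and $\Phi(p_1)=X+k_1$, where $k_i\in\Z$. Given a long $g\in\M$, choose $q_0,q_1$ from a fixed finite subset of $\M$ so that $\Phi(p_igq_i)\in E+\Z$. Then $\Phi(p_igq_i)=E+\lambda(p_igq_i)$, so the word distance from $p_i^{-1}x$ to $gq_ix$ is $\lambda(p_igq_i)$. On a geodesic joining these points, let $z_i$ be the vertex at distance $k_i+\lfloor\lambda(g)/2\rfloor$ from the start. Put $g_{ij}=z_iz_j^{-1}g$. The first part of the $i$th geodesic, followed by a translate of the second part of the $j$th, shows that
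\begin{equation}\label{eq:exchange}
|x^{-1}p_ig_{ij}q_jx|\le k_i-k_j+\lambda(p_jgq_j).
\end{equation}

Suppose that $z_0=z_1$. Then $g_{10}=g$, and \eqref{eq:exchange} gives $\Phi(p_1gq_0)_{xx}\le k_1+\lambda(gq_0)$. But $\Phi(p_1gq_0)=X+k_1+\lambda(gq_0)$, so $X_{xx}\le0$. It therefore suffices to find one $g$ for which $z_0=z_1$.

Suppose that $z_0\ne z_1$. Represent isometries by matrices in $\mathrm{SL}_2(\mathbb R)$, so that the Euclidean norm satisfies $\|g\|^2=2\cosh d(o,go)$. There is $\varrho>1$ such that every $t\ne1$ in $\Gamma$ has $|\operatorname{tr}t|\ge2\varrho$. Apply the identity
\[
tg+t^{-1}g=(\operatorname{tr}t)\,g
\]
with $t=z_0z_1^{-1}$. It shows that one of $g_{01},g_{10}$, say $g'=g_{ij}$, satisfies
\begin{enumerate}[(i)]
\item $\|g'\|\ge\varrho\|g\|$.
\end{enumerate}
This element has two further properties:
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item if $g'\in\M$, then $\lambda(g')\le\lambda(g)$;
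\item the distance from $\partial^\pm g'$ to $\partial^\pm g$ tends to $0$ as $|g|\to\infty$.
\end{enumerate}
For (ii), additivity and \eqref{eq:exchange} give $\lambda(g')\le\lambda(g)+\lambda(X)<\lambda(g)+\eta$, and both $\lambda(g)$ and $\lambda(g')$ lie in $\eta\Z$. For (iii), note that $z_0$ and $z_1$ are within bounded distance of the midpoint of a word geodesic from $1$ to $g$. Hence
\[
d(o,z_io)+d(z_io,g'o)=d(o,z_io)+d(z_jo,go)\le d(o,go)+C\le d(o,g'o)+C.
\]
So $z_io$ is within bounded distance of both $[o,go]$ and $[o,g'o]$. Likewise the point $g'^{-1}z_io=g^{-1}z_jo$ is within bounded distance of both $[o,g^{-1}o]$ and $[o,g'^{-1}o]$. These two points are far from $o$, which proves (iii).

\emph{Step 4: The exchanges must stop.} Fix $f\in\M$, and let
\[
\mu(r)=\max\{\|g\|:\ g\in\M,\ \lambda(g)\le r\}.
\]
Since $\mu$ grows at most exponentially, there are a constant $C_0$ and arbitrarily large $r$ with $\mu(r+2\lambda(f))\le C_0\mu(r)$. For such an $r$, let $g_*$ attain $\mu(r)$. Start from $g=fg_*f$, whose norm is at least $\mu(r)/\|f\|^2$, and replace $g$ by $g'$ for as long as $z_0\ne z_1$.

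Fix $J$ with $\varrho^J>C_0\|f\|^2$. As $r\to\infty$, the initial points $\partial^\pm g$ approach the arcs $f^{\pm1}I^\pm$, which lie in the interiors of $I^\pm$. By (iii) and Lemma~\ref{lem:gate}(a), for large $r$ the first $J$ replacements cannot lead out of $\M$. By (i) and (ii), $J$ replacements would produce an element of $\M$ with stable length at most $r+2\lambda(f)$ and norm greater than $C_0\mu(r)$. This is impossible. So we reach an element with $z_0=z_1$, and $X_{xx}\le0$.

\emph{Step 5: Conclusion.} Let $y,y'\in B$. Write $E=E^k$ with $k>|B|+1$. A chain of indices attaining $(E^k)_{yy'}$ repeats some interior index $x$, so
\[
E_{yy'}\ge E_{yx}+E_{xx}+E_{xy'}\ge E_{yy'}+E_{xx}.
\]
Since $E=E^2$ forces $E_{xx}\ge0$, we get $E_{xx}=0$ and $E_{yy'}=E_{yx}+E_{xy'}$. As $X=EXE$ and $X_{xx}\le0$, it follows that $X_{yy'}\le E_{yy'}$. By monotonicity,
\[
E\ge X\ge X^2\ge\dots\ge X^d=E+d\lambda(X)\ge E
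\]
entrywise. This proves \eqref{eq:claim}.

Thus $\lambda$ is an isomorphism from $Q$ onto $\eta\Z$. As $\lambda(E+1)=1$, we have $\eta=1/m$ for an integer $m$, which proves (a). For (b), let $\phi(j)$ be the least diagonal entry of the element of $Q$ with $\lambda=j/m$, and use \eqref{eq:Phi}. For (c), note that $\lambda$ is also additive on $\M_{--}=\M^{-1}$. Therefore
\[
2\lambda(UV)=\lambda(UV\cdot U^{-1}V^{-1})=\lambda(VU^{-1}\cdot V^{-1}U)=2\lambda(U^{-1}V).\qedhere
\]
\end{proof}

From now on $G$, $\M$, $\A$, $\ell$ and $m$ are those of Proposition~\ref{prop:length}.

\subsection{Switches}\label{ssec:switch}

Let $G^*$ be any gate; it will play the role of the corridor. Let $\alpha$ be a primitive class. The \emph{lifts} of $\alpha$ are the axes of its elements, and $N(\alpha)$ is the number of $\Gamma$-orbits of unordered pairs of crossing lifts (A3).

Suppose that a lift passes some translate of $G^*$, in either direction. The translates that it passes form a sequence $(K_i)_{i\in\Z}$, periodic modulo $\Gamma$. We call them \emph{passages}, positive or negative according to the direction. The smallest segment $E_i$ containing $K_i$ and $K_{i+1}$ is an \emph{excursion}. An excursion is \emph{solitary} if no other lift passes it in either direction. Equivalently, its unoriented $\Gamma$-orbit occurs once per period.

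The lifts that pass $G^*$ itself, in either direction, are the \emph{strands}. There is one for each passage in a period. A strand has a left end in $I^-(G^*)$ and a right end in $I^+(G^*)$. Order these arcs so that two strands cross exactly when their left ends and their right ends are in opposite orders.

A \emph{switch} is a positive passage $K_i$ followed by a negative passage $K_{i+1}$, such that $E_{i-1}$, $E_i$ and $E_{i+1}$ are solitary. It determines a factorization $\alpha=[UV]$ with $U\in\M_{+-}(G^*)$ and $V\in\M_{-+}(G^*)$, where $U$ corresponds to $E_i$. To \emph{flip} the switch is to replace $\alpha$ by $[U^{-1}V]$. The new curve runs through $E_i$ backwards and through the other excursions as before. At $G^*$, the two strands of the switch exchange the excursions adjacent to them on the right. The list of unoriented excursions modulo $\Gamma$ is unchanged. Hence the new class is primitive, and different switches can be flipped independently.

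Consider $r$ switches of $\alpha$. Let the two strands of the $k$th have left ends $\xi_k<\xi_k'$ and right ends $\eta_k<\eta_k'$. For $\eps\in\{0,1\}^r$, form a diagram of chords $\mathcal D_\eps$ from the strands of $\alpha$ by joining $\xi_k,\xi_k'$ to $\eta_k,\eta_k'$ in the same order if $\eps_k=0$, and in the opposite order if $\eps_k=1$. All other strands are retained. Let $\alpha_\eps$ be the class obtained by flipping the switches whose strands have been rejoined.

\begin{proposition}\label{prop:switch}
The difference between $N(\alpha_\eps)$ and the number of crossing pairs of $\mathcal D_\eps$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
The images in $T$ of two crossing lifts meet in a finite segment $Z$, possibly a single vertex. We count separately the pairs for which $Z$ does not contain a passage and those for which it does.

\emph{Pairs with no common passage.} Call two gates $A,A'$ \emph{linked} if the arcs $I^\pm(A)$ and $I^\pm(A')$ are pairwise disjoint and alternate around the circle. Let $\operatorname{lk}(A,A')$ be the number of $g\in\Gamma$ for which $A$ and $gA'$ are linked. It depends only on the unoriented orbits of $A$ and $A'$.

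Gates $A,A'$ lying on two lifts are linked if and only if the lifts cross and $Z$ lies in the interior of both $A$ and $A'$. Indeed, if the gates are linked, each lift misses the two half-planes at the ends of the other gate. Conversely, if $Z$ is interior to both, the four end edges lie on four different branches issuing from $Z$.

Along one lift, let $i_0$ be the last index for which $K_i$ starts strictly before $Z$, and $i_1$ the first for which $K_i$ ends strictly after $Z$. Then $Z$ is interior to $\max(i_0-i_1+2,0)$ excursions and to $\max(i_0-i_1+1,0)$ passages. The difference of these numbers is $1$ if $Z$ contains no passage, and $0$ otherwise. So the number of orbits of crossing pairs with no common passage is
\[
\frac12\sum_{i,j}\big(\operatorname{lk}(E_i,E_j)-2\operatorname{lk}(E_i,K_j)+\operatorname{lk}(K_i,K_j)\big),
\]
where $i$ and $j$ run over a period. Flips do not change this sum.

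\emph{Pairs with a common passage.} An orbit of crossing pairs with exactly $\nu\ge1$ common passages is represented by exactly $\nu$ pairs of strands. So we must count crossing pairs of strands, each with weight $1/\nu$.

Take two strands that belong to none of the $r$ switches, and follow them to the right for as long as they share excursions. A shared excursion is not solitary, so neither strand arrives at a switch. They finally take different excursions, whose far arcs are disjoint and determine the order of the right ends. The same holds on the left. Thus flips affect neither $\nu$ nor whether the strands cross.

If one of the strands belongs to a switch, then $\nu=1$. On each side the two adjacent excursions differ, and they determine the order of the ends. Hence the strands cross in $\alpha_\eps$ exactly when the corresponding chords cross in $\mathcal D_\eps$.
\end{proof}

In particular $N(\alpha_\eps)$ is a polynomial of degree at most two in $\eps$. Write $\partial_k$ for the change when $\eps_k$ goes from $0$ to $1$. Counting crossings gives
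\begin{equation}\label{eq:first}
\partial_kN=1+2B_k,
\end{equation}
where $B_k$ is the number of chords of $\mathcal D_\eps$ from the open arc $(\xi_k,\xi_k')$ to the open arc $(\eta_k,\eta_k')$. If $\mathbf 1_k^-$ and $\mathbf 1_k^+$ denote the indicators of these arcs, then for $l\ne k$,
\begin{equation}\label{eq:second}
\partial_l\partial_kN=-2\big(\mathbf 1_k^-(\xi_l)-\mathbf 1_k^-(\xi_l')\big)\big(\mathbf 1_k^+(\eta_l)-\mathbf 1_k^+(\eta_l')\big).
\end{equation}

\section{Proof of the Main Theorem: Outline}\label{sec:strategy}

A \emph{tiling} is a partition of $\Z$ into intervals, called tiles, each labeled by a block $a$ and having $\ell(a)$ elements. Let $\tau$ be the shift on tilings. Let $\Omega_n$ be the set of tilings fixed by $\tau^n$, and let $\PP_n$ be the uniform distribution on $\Omega_n$. A tiling in $\Omega_n$ spells a cyclic word in $\A$, and so determines a conjugacy class. Every primitive class that meets $\M$ and has $\ell=n$ arises from exactly $n$ tilings. We regard $N$ as a function on $\Omega_n$ and put
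\[
\psi_n(t)=\EE_ne^{itN}.
\]
A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$, and an event is negligible if its probability is. Let $\beta>0$ be the exponential growth rate of $(\Gamma,S)$, and put $p(g)=e^{-\beta\lambda(g)}$.

The following three results are proved in sections \ref{sec:renewal}, \ref{sec:ustat} and \ref{sec:high}, respectively.

\begin{proposition}\label{prop:count}
The function $p$ is a probability distribution on $\A$, under which $\ell$ has an exponentially decaying tail. Moreover $|\Omega_n|=e^{\beta n/m}(1+O(e^{-cn}))$, and only $O(e^{(\beta-c)n})$ classes of word length at most $n$ are imprimitive or disjoint from $\M$.
\end{proposition}

\begin{proposition}\label{prop:low}
There are constants $\kappa_0,\sigma_0\ge0$ such that for $|s|\le n^{1/8}$,
\[
\big|e^{-is\kappa_0\sqrt n}\,\psi_n(sn^{-3/2})-e^{-\sigma_0^2s^2/2}\big|
\le C\,\frac{|s|+|s|^3}{\sqrt n}\,e^{-c\sigma_0^2s^2}+C\,\frac{1+s^2}{n}.
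\]
\end{proposition}

\begin{proposition}\label{prop:high}
The function $\psi_n(t)$ is negligible, uniformly for $n^{-11/8}\le|t|\le\pi$.
\end{proposition}

\begin{proof}[Proof of the Main Theorem and Main Theorem$^*$]
If $\sigma_0$ were $0$, Proposition~\ref{prop:low} would give $|\psi_n(n^{-11/8})|\to1$, contrary to Proposition~\ref{prop:high}. So $\sigma_0>0$. Let $D_n(s)$ denote the left side in Proposition~\ref{prop:low}. The two propositions give
\[
\int_{|s|\le\pi n^{3/2}}D_n(s)\,ds=O(n^{-1/2}+n^{-5/8}).
\]
By Fourier inversion, $\PP_n\{N=k\}$ is given by \eqref{eq:main} with the constants $\kappa_0,\sigma_0$.

Since $N=O(n^2)$, we also have $D_n(s)\le C|s|\sqrt n$. Using this for $|s|\le1/n$ and the propositions elsewhere, we get $\int_{|s|\le\sqrt n}D_n(s)|s|^{-1}ds=O(n^{-1/2})$. Esseen's inequality (A6) now gives the estimate of Main Theorem$^*$ for $\PP_n$. Because $N\ge0$, the Gaussian limit forces $\kappa_0>0$.

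By Proposition~\ref{prop:length}(b), the solutions of $\phi(j)=n$ are $j=mn+d_1,\dots,mn+d_m$, for fixed integers $d_i$. So Proposition~\ref{prop:count} gives $|\F_n|\sim Ce^{\beta n}/n$. It also shows that the law of $N$ on $\F_n$ is, up to an exponentially small error in total variation, a mixture of its laws under the measures $\PP_{mn+d_i}$. A bounded change of $n$ changes the Gaussian term in \eqref{eq:main} by $O(n^{-2})$, and its distribution function by $O(n^{-1/2})$. Both theorems follow, with $\kappa=m^2\kappa_0$ and $\sigma^2=m^3\sigma_0^2$.
\end{proof}

\begin{remark}\label{rem:sharp}
The error in \eqref{eq:main} cannot be $o(n^{-2})$ for both $S$ and $S'=S\cup S^2$. Indeed, let $\gamma_n(k)$ be the Gaussian term for $S$. The classes of $S'$-length $n$ are those of $\F_{2n}\cup\F_{2n-1}$, so the Gaussian term for $S'$ is $\gamma_{2n}$. The share of $\F_{2n-1}$ in this union is bounded below. If both errors were $o(n^{-2})$, then $\sup_k|\gamma_{2n}(k)-\gamma_{2n-1}(k)|$ would be $o(n^{-2})$. But the centers differ by about $4\kappa n$ and the maximal slopes have order $n^{-3}$, so this supremum has order $n^{-2}$.
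\end{remark}

\section{The Associated Renewal Process}\label{sec:renewal}

\subsection{Counting blocks and classes}

The following argument is a version of growth tightness; compare \cite{AL}.

\begin{proof}[Proof of Proposition~\ref{prop:count}]
By submultiplicativity of sphere sizes, $\sum_\Gamma e^{-s|g|}$ converges exactly when $s>\beta$. By Lemma~\ref{lem:gate}(a,b), the same is true of
\[
\sum_{g\in\M}e^{-s\lambda(g)}=\sum_{k\ge1}\Big(\sum_{a\in\A}e^{-s\lambda(a)}\Big)^k.
\]
Letting $s$ decrease to $\beta$ gives $\sum_\A p(a)=1$.

Choose a compact set $K\subset\mathcal C$ with $\Gamma K=\mathcal C$, such that every line in $\mathcal C$ that passes $G$ meets $K$ strictly between the extreme walls of $G$. Let $\mathcal X$ be the set of $g$ for which some geodesic segment from $K$ to $gK$ passes no translate of $G$. Every block lies in $\mathcal X$. By (A2), every class $\alpha$ disjoint from $\M$ has a representative in $\mathcal X$ of length at most $|\alpha|+C$.

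For $g\in\mathcal X$ choose $f,f'\in\Gamma_1$ with $fgf'\in\M$. Up to boundedly many edges at its ends, $\seg{fgf'}$ is the image in $T$ of a segment that passes no translate of $G$. So $fgf'$ is a product of boundedly many blocks. Hence $\sum_{\mathcal X}e^{-\beta|g|}<\infty$, and the number $b(n)$ of $g\in\mathcal X$ with $|g|\le n$ is $o(e^{\beta n})$.

Cutting a segment in two and using (A1) gives $b(n+n')\le b(n+C)\,b(n'+C)$. Thus $n\mapsto b(n+2C)$ is submultiplicative. It is less than $e^{\beta n}$ for some $n$, so $b(n)=O(e^{(\beta-c)n})$. This gives the exponential tail, and the bound for classes disjoint from $\M$.

Let $u_n$ be the sum of $p(g)$ over $g\in\M\cup\{1\}$ with $\ell(g)=n$, and let $\bar\ell=\sum_\A\ell(a)p(a)$. By Proposition~\ref{prop:length}(a) and (A5),
\begin{equation}\label{eq:renewal}
u_n=1/\bar\ell+O(e^{-cn}).
\end{equation}
Sorting tilings by the tile that contains $0$, we obtain
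\[
e^{-\beta n/m}|\Omega_n|=\sum_a\ell(a)p(a)u_{n-\ell(a)}=1+O(e^{-cn}).
\]
Finally, an imprimitive class that meets $\M$ is a proper power of a word in $\A$. There are $O(ne^{\beta n/2})$ such classes of word length at most $n$.
\end{proof}

\subsection{Mixing}

Let $\PP$ be the law of the stationary renewal process with block distribution $p$. This is the $\tau$-invariant measure on tilings under which a given row of consecutive tiles, spelling $g$, has probability $p(g)/\bar\ell$. The \emph{restriction} of a tiling to $J\subset\Z$ is the collection of its tiles that meet $J$. Two tilings \emph{agree} on $J$ if they have the same restriction.

\begin{lemma}\label{lem:mix}
\begin{enumerate}[(a)]
\item Under $\PP$, the joint law of the restrictions to $(-\infty,0]$ and $[k,\infty)$ is within $Ce^{-ck}$, in total variation, of the product of their laws.
\item If $J$ is an interval of length at most $0.95n$, the laws of the restriction to $J$ under $\PP_n$ and $\PP$ are within $Ce^{-cn}$ in total variation.
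\end{enumerate}
\end{lemma}

\begin{proof}
Two rows spelling $g$ and $g'$, separated by a gap of length $r$, have joint probability $p(g)u_rp(g')/\bar\ell$ under $\PP$. A row spelling $g$, with $\ell(g)\le n$, has probability $p(g)u_{n-\ell(g)}(1+O(e^{-cn}))$ under $\PP_n$. Discard the exponentially unlikely event that a tile at an end of one of the intervals is longer than $k/3$ in (a), or $n/100$ in (b), and apply \eqref{eq:renewal}.
\end{proof}

In particular, under $\PP_n$ the event that some tile is longer than $\log^2n$ is negligible.

\subsection{Separation of lifts}\label{ssec:sep}

For each block $a$, fix $\ell(a)$ vertices, with repetitions allowed, evenly spaced along a word geodesic from $1$ to $a$. Concatenation then assigns to each tiling $\omega$ a path $(b_i)_{i\in\Z}$ in $\Gamma$, which we normalize by $b_0=1$. By Lemma~\ref{lem:gate}(b),
\[
|b_i^{-1}b_j|=|i-j|/m+O(1).
\]
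So the points $b_io$ lie within a uniform Hausdorff distance $D$ of a line $L(\omega)$, with endpoints $\xi^\pm(\omega)$. We have $L(\tau^i\omega)=b_i^{-1}L(\omega)$, and for $\omega\in\Omega_n$ the line $L(\omega)$ is a lift of the class of $\omega$. If two tilings agree on $[-k,k]$, their endpoints differ by at most $Ce^{-ck}$.

Let $\Gamma_0=\{g:d(o,go)\le2D+2\}$. Define $\Delta(\omega,\omega')$ to be the least distance between an endpoint of $L(\omega)$ and an endpoint of $gL(\omega')$, over $g\in\Gamma_0$. Define $\Delta_{ij}(\omega)$ in the same way for the pair $\tau^i\omega,\tau^j\omega$, but omitting $g=b_i^{-1}b_j$, for which the two lines coincide.

\begin{lemma}\label{lem:sep}
For $0<\delta<1$, uniformly in the tiling $\omega$ and the integers $i,j$,
\[
\PP\{\omega':\Delta(\omega,\omega')\le\delta\}\le C\delta^c
\qquad\text{and}\qquad
\PP\{\Delta_{ij}\le\delta\}\le C\delta^c.
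\]
\end{lemma}

\begin{proof}
We first show that $\xi^+$ lies in an arc of length $\delta$ with probability at most $C\delta^c$, even if the arc depends on the restriction to $(-\infty,0]$. Given that restriction, the blocks $a_1,a_2,\dots$ that follow the block $a_0$ at the origin are independent with law $p$. The point $\xi^+$ lies in $ga_1\cdots a_kI^+$, where $g$ is determined by the restriction and $|g|\le C\ell(a_0)$. These arcs are disjoint for distinct words $a_1\cdots a_k$, and have length at least $\exp\{-C\ell(a_0\cdots a_k)\}$.

Let $k$ be a small multiple of $\log(1/\delta)$. Outside an event of probability $Ce^{-ck}$ we have $\ell(a_0\cdots a_k)\le Ck$, and then the arc containing $\xi^+$ is longer than $\delta$. At most two such arcs meet the given arc, and each has conditional probability at most $(\max p)^k$. This proves the assertion. The same argument applies to $\xi^-$, and the first inequality follows.

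For the second we may take $i=0$. Put $d=|j|+1$. If $\Delta_{0j}\le\delta$, an endpoint of $L(\omega)$ is within $\delta$ of an endpoint of $gL(\omega)$, for one of at most $e^{Cd}$ elements $g\ne1$ with $|g|\le Cd$. Fix $g$. The pairs $(\xi^+,g\xi^-)$ and $(\xi^-,g\xi^+)$ are covered by the assertion above. For the other two pairs, note that the points moved at most $\delta$ by $g$ lie in two arcs of length $C(\|g\|\delta)^{1/2}$, because the quadratic form $v\mapsto\det(v,gv)$ has discriminant $(\operatorname{tr}g)^2-4\ge c$. Hence
\[
\PP\{\Delta_{0j}\le\delta\}\le Ce^{Cd}\delta^c.
\]
On the other hand, by Lemma~\ref{lem:mix}(a) we can couple $\omega,\tau^j\omega$ with two independent tilings that agree with them on $[-d/3,d/3]$, except with probability $Ce^{-cd}$. The first inequality then gives
\[
\PP\{\Delta_{0j}\le\delta\}\le C(\delta+e^{-cd})^c.
\]
Use the former bound when $d$ is less than a small multiple of $\log(1/\delta)$, and the latter otherwise.
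\end{proof}

\section{U-Statistics and Low Frequencies}\label{sec:ustat}

\subsection{The intersection kernel}

For $x\in\Hy$ put
\[
\zeta_\omega(x)=\frac{(D+1-d(x,o))_+}{\max\big\{1,\ \sum_i(D+1-d(x,b_io))_+\big\}}.
\]
These functions are uniformly Lipschitz, are supported in a fixed ball, and depend only on the restriction of $\omega$ to a fixed interval. On $L(\omega)$ we have $\sum_i\zeta_{\tau^i\omega}(b_i^{-1}x)=1$. Define
\[
h(\omega,\omega')=\sum_g\zeta_\omega(x_g)\,\zeta_{\omega'}(g^{-1}x_g),
\]
where the sum is over the $g\in\Gamma$ for which $L(\omega)$ and $gL(\omega')$ cross transversally, and $x_g$ is the crossing point. Only elements of $\Gamma_0$ contribute. The kernel $h$ is bounded, nonnegative and symmetric. Write $h_{ij}(\omega)=h(\tau^i\omega,\tau^j\omega)$. If $\omega\in\Omega_n$ represents a primitive class, then by (A3),
\begin{equation}\label{eq:U}
N=\frac12\sum_{i,j=1}^nh_{ij}.
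\end{equation}

Suppose that $\tilde\omega,\tilde\omega'$ agree with $\omega,\omega'$ on $[-k,k]$. In the Klein model, two crossing chords whose endpoints are at least $\Delta$ apart meet at an angle of at least $c\Delta$. Moving the endpoints by $\epsilon<\Delta/4$ does not affect whether two such chords cross, and it moves the crossing point by $O(\epsilon/\Delta)$. Therefore
\begin{equation}\label{eq:stable}
|h(\tilde\omega,\tilde\omega')-h(\omega,\omega')|\le C\min\{1,\ e^{-ck}/\Delta(\omega,\omega')\}.
\end{equation}
The same bound holds for $h_{ij}$, with $\Delta_{ij}$ in place of $\Delta$. Indeed, the omitted element $b_i^{-1}b_j$ can lie in $\Gamma_0$ only if $|i-j|\le C$, and then, for large $k$, it is the same for both tilings and contributes to neither sum.

Let $\operatorname{osc}_kh_{ij}(\omega)$ be the oscillation of $h_{ij}$ over the tilings that agree with $\omega$ within distance $k$ of $i$ and of $j$. By Lemma~\ref{lem:sep},
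\begin{equation}\label{eq:osc}
\EE\operatorname{osc}_kh_{ij}\le Ce^{-ck}.
\end{equation}
By \eqref{eq:stable} and the same lemma, the Hoeffding projection $H(\omega)=\int h(\omega,\omega')\,d\PP(\omega')$ satisfies
\begin{equation}\label{eq:H}
|H(\tilde\omega)-H(\omega)|\le Ce^{-ck}\qquad\text{if $\tilde\omega$ and $\omega$ agree on $[-k,k]$.}
\end{equation}
Put $\kappa_0=\frac12\EE H$ and $h^*(\omega,\omega')=h(\omega,\omega')-H(\omega)-H(\omega')+2\kappa_0$. Then $h^*$ integrates to zero in each variable, and \eqref{eq:U} becomes
\begin{equation}\label{eq:hoeff}
N=\kappa_0n^2+n\Lambda_n+R_n,\qquad
\Lambda_n=\sum_{i=1}^n(H\circ\tau^i-2\kappa_0),\qquad
R_n=\frac12\sum_{i,j=1}^nh^*_{ij}.
\end{equation}

\subsection{The quadratic term}

The following estimate is of a standard type; compare \cite{DK}.

\begin{lemma}\label{lem:four}
We have $\sum_{i,j,i',j'=1}^n|\EE_nh^*_{ij}h^*_{i'j'}|\le Cn^2$.
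\end{lemma}

\begin{proof}
The indices matter only modulo $n$, so we may place them in an interval of length $3n/4$. By \eqref{eq:osc} and \eqref{eq:H} with $k=n/20$, and by Lemma~\ref{lem:mix}(b), replacing $\EE_n$ by $\EE$ then causes an error $O(e^{-cn})$.

Suppose that one index, say $i$, is at distance at least $r$ from the other three. Apply Lemma~\ref{lem:mix}(a) on both sides of $i$. It yields a coupling of $\omega$ with independent tilings $\omega',\omega''$ such that, except with probability $Ce^{-cr}$, $\omega$ agrees with $\omega'$ within distance $r/3$ of $i$, and with $\omega''$ within distance $r/3$ of the other indices. By \eqref{eq:stable}--\eqref{eq:H} and Lemma~\ref{lem:sep},
\[
\EE h^*_{ij}h^*_{i'j'}=\EE\big[h^*(\tau^i\omega',\tau^j\omega'')\,h^*_{i'j'}(\omega'')\big]+O(e^{-cr}).
\]
The expectation on the right vanishes on integrating over $\omega'$. There are $O(n^2(r+1)^2)$ quadruples in which every index is within cyclic distance $r$ of another. Summing over $r$ proves the lemma.
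\end{proof}

\subsection{The linear term}

\begin{lemma}\label{lem:linear}
There is $\sigma_0\ge0$ such that the following hold, up to negligible errors, for $\theta=s/\sqrt n$ and $|s|\le n^{1/8}$.
\begin{enumerate}[(a)]
\item Let $J$ be an interval of length between $n/4$ and $0.95n$. Outside a negligible event, the conditional expectation of $e^{i\theta\Lambda_n}$ under $\PP_n$, given the restriction to $J$, has modulus at most $Ce^{-c\sigma_0^2s^2}$.
\item $|\EE_ne^{i\theta\Lambda_n}-e^{-\sigma_0^2s^2/2}|\le Cn^{-1/2}(|s|+|s|^3)e^{-c\sigma_0^2s^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use transfer operators, as in \cite{PP}. For $x\in\A^\Z$, let $F_0(x)$ be the sum of $H-2\kappa_0$ over the $\ell(x_0)$ tilings that spell $x$ and have the origin in the tile $x_0$. Then $|F_0(x)|\le C\ell(x_0)$, and $F_0$ has mean zero under $p^\Z$. By \eqref{eq:H}, $F_0$ varies by at most $Ce^{-ck}$ when $x_{-k},\dots,x_k$ are fixed.

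Let $\varsigma$ be the shift on $\A^\Z$. Let $x^*$ be $x$ with all its negative coordinates replaced by one fixed block, and put
\[
W(x)=\sum_{j\ge0}\big(F_0(\varsigma^jx)-F_0(\varsigma^jx^*)\big),\qquad F=F_0-W+W\circ\varsigma.
\]
This is Sinai's construction. The function $F$ depends only on $x_0,x_1,\dots$ and has the three properties just listed for $F_0$, with a smaller $c$. For a word $g$ and a one-sided sequence $x$, let $F_g(x)$ be the sum of $F$ over the shifts of $gx$ that begin inside $g$. If a period of $\omega\in\Omega_n$ spells $g$, then $\Lambda_n=F_g(ggg\cdots)$.

Fix $\vartheta<1$ close to $1$. Consider the Banach space of bounded functions of one-sided sequences that vary by $O(\vartheta^k)$ when the first $k$ coordinates are fixed. On it define
\[
\mathcal L_{z,\theta}f(x)=\sum_{a\in\A}p(a)z^{\ell(a)}e^{i\theta F(ax)}f(ax).
\]
Because of the exponential tail, this family is analytic for $|z|\le1+c$ and $|\theta|\le c$. The operator $\mathcal L_{z,0}$ multiplies constants by $\sum p(a)z^{\ell(a)}$. On the quotient by the constants its norm is at most $\vartheta\sum p(a)|z|^{\ell(a)}<1$. So, for small $c$, the operator $1-\mathcal L_{z,0}$ is invertible throughout the disc except at $z=1$.

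Near $(z,\theta)=(1,0)$, the operator $\mathcal L_{z,\theta}$ has a simple isolated eigenvalue near $1$, which is analytic, as is its projection \cite{kato}. At $(1,0)$ the derivative of this eigenvalue is $\bar\ell$ in $z$ and $0$ in $\theta$. Hence for small $\theta$ the only singularity of $(1-\mathcal L_{z,\theta})^{-1}$ in the disc is a simple pole $z=1/\rho(\theta)$, with $\rho(0)=1$ and $\rho'(0)=0$. The coefficient of $z^k$ in $(1-\mathcal L_{z,\theta})^{-1}f$ is, by Cauchy's formula,
\begin{equation}\label{eq:op}
\sum_{\ell(g)=k}p(g)e^{i\theta F_g(x)}f(gx)=\rho(\theta)^k\,\Pi_\theta f(x)+O(e^{-ck}\|f\|).
\end{equation}
Here $\Pi_\theta$ is analytic in $\theta$, and $\Pi_01=1/\bar\ell$. For real $\theta$ we have $|\rho(\theta)|\le1$ and $\rho(-\theta)=\overline{\rho(\theta)}$. So $\log\rho(\theta)=-\sigma_0^2\theta^2/2+O(|\theta|^3)$ for some $\sigma_0\ge0$. In the range of the lemma this gives
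\begin{equation}\label{eq:rho}
\rho(\theta)^k=e^{-\sigma_0^2s^2k/(2n)}\big(1+O(|s|^3/\sqrt n)\big)\qquad(k\le n).
\end{equation}

(a) Let the restriction to $J$ spell $v$. We may assume that its tiles have length at most $\log^2n$, so that $v$ has at least $cn/\log^2n$ blocks. The rest of the period spells a word $g$ with $\ell(g)=k=n-\ell(v)\ge n/30$, which has conditional law $p(g)/u_k$. With $x=vvv\cdots$ we have $\Lambda_n=F_g(x)+F_v(gx)$, up to a negligible error. Apply \eqref{eq:op} to $f=e^{i\theta F_v}$, whose norm is bounded, and use \eqref{eq:rho}.

(b) Let $a$ be the block at the origin and $g$ the rest of the period. Put $\Lambda_n'=F_g(x)$ for a fixed sequence $x$. Sum \eqref{eq:op}, with $f=1$ and $k=n-\ell(a)$, against the weights $\ell(a)p(a)$. Up to a negligible error, this gives
\[
\EE_ne^{i\theta\Lambda_n'}=\rho(\theta)^n(1+O(|\theta|)).
\]
The difference $\Lambda_n'-\Lambda_n$ is $O(\ell(a))$. Outside a negligible event it is determined, up to a negligible error, by the restriction to $[-n/4,n/4]$. So by (a),
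\[
\big|\EE_n\big[(e^{i\theta(\Lambda_n'-\Lambda_n)}-1)\,e^{i\theta\Lambda_n}\big]\big|\le C|\theta|e^{-c\sigma_0^2s^2},
\]
again up to a negligible error. Now (b) follows from \eqref{eq:rho}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:low}}

Put $t=sn^{-3/2}$ and $\theta=nt$. Imprimitive classes are exponentially rare, and $\EE_nR_n^2\le Cn^2$ by Lemma~\ref{lem:four}. So \eqref{eq:hoeff} gives
\[
e^{-it\kappa_0n^2}\psi_n(t)=\EE_ne^{i\theta\Lambda_n}+it\,\EE_n[R_ne^{i\theta\Lambda_n}]+O\big((1+s^2)/n\big).
\]
The first term is handled by Lemma~\ref{lem:linear}(b).

For the second, divide $\Z/n\Z$ into ten nearly equal arcs. Split $R_n$ into one hundred sums, according to the arcs that contain $i$ and $j$. Each sum has $L^1$ norm $O(n)$, by Lemma~\ref{lem:four}. The two arcs, enlarged by $n/20$ on each side, lie in an interval $J$ of length $0.9n$. By \eqref{eq:osc}, \eqref{eq:H} and Lemma~\ref{lem:mix}(b), the sum is a function of the restriction to $J$, up to an error that is negligible in $L^1$. Lemma~\ref{lem:linear}(a) therefore bounds the second term by $C|t|ne^{-c\sigma_0^2s^2}$ plus a negligible quantity. \qed

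\section{Switches and High Frequencies}\label{sec:high}

\subsection{The supply of switches}

\begin{lemma}\label{lem:supply}
For each $\delta\in(0,1/10)$ there is $\delta'\in(0,\delta/2)$ with the following property. Apart from a negligible event, $\Omega_n$ can be partitioned into cubes $\{0,1\}^r$, on each of which $N$ is a constant plus the number of crossing pairs of a diagram $\mathcal D_\eps$ as in section~\ref{ssec:switch}. Moreover:
\begin{enumerate}[(a)]
\item The diagram has at most $n^{1-\delta'}$ chords.
\item Each side contains $q\ge\log^2n$ disjoint arcs, called cells and numbered in increasing order. For all $x<y$ and $u<v$ there are at least $n^{1-\delta}$ switches of \emph{type} $(x,y;u,v)$, that is, with left ends in the cells $x,y$ and right ends in the cells $u,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The corridor.} Call $g\in\M_{\eps\eps'}$ a \emph{step} if $\seg g$ contains no translate of $G$, in either orientation, except at its two ends. Every element of the sets $\M_{\eps\eps'}$ is cut into steps by these translates, compatibly with concatenation and inversion. By Lemma~\ref{lem:gate}(b), the steps of a block $a$ have word length at most $C_1\ell(a)$, for a constant $C_1$.

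Let $\gamma\ne1$ fix a vertex of $T$. For each $k$, the set $\Gamma_1\gamma^k\Gamma_1$ contains an element of $\M$. Its segment has boundedly many edges, so it has boundedly many steps. One of them, $w_0$, thus satisfies $ck\le|w_0|\le Ck$ when $k$ is large. Fix $U_0\in\M_{+-}$ and $V_0\in\M_{-+}$. Choose $w_1\in\{1,U_0\}$ and $w_2\in\{1,V_0\}$, according to the signs of $w_0$, so that $w=w_1w_0w_2\in\M$. Let $k$ be the integer part of a small multiple of $\delta\log n$, so that $p(w)^2\ge n^{-\delta/2}$. Put $G^*=\seg{w_0}$.

Call a block \emph{long} if $C_1\ell(a)\ge|w_0|$. The long blocks have total probability at most $n^{-2\delta'}$, for some $\delta'\in(0,\delta/2)$. By Lemma~\ref{lem:mix}(b), applied to each half of the period, and Chernoff's bound, a period contains $O(n^{1-2\delta'})$ long blocks, outside a negligible event. Every passage through $G^*$ is a step $w_0^{\pm1}$, so it lies in a long block. A block of length at most $\log^2n$ contains $O(\log^2n)$ passages. So, outside a negligible event, there are at most $n^{1-\delta'}$ strands.

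\emph{Cells and patterns.} Fix distinct blocks $a,b$. Let $\mathcal W$ be the set of products of $j$ factors, each equal to $ab$ or $ba$, where $\log^2n\le q=2^j<2\log^2n$. The left cells are the arcs $(xw_1)^{-1}I^-$ and the right cells are the arcs $w_0w_2uI^+$, for $x,u\in\mathcal W$. We identify each word with the number of its cell on the relevant side.

For $x<y$ and $u<v$, a \emph{pattern} of type $(x,y;u,v)$ is an element
\[
Y=P\,x\,w\,U\,w^{-1}y^{-1}V_0\,P'\in\M,\qquad U=u\,Z\,U_0\,v^{-1},
\]
where $P,Z,P'\in\M$ have $\ell=\lceil\log^2n\rceil$ and contain no long block. The inverse of the factor $U_0(ywv)^{-1}V_0$ is conjugate to $(ywv)(U_0^{-1}V_0^{-1})$. So this factor has length $\ell(ywv)$ plus a constant, and all patterns have the same length $\ell_*=O(\log^2n)$. By \eqref{eq:renewal}, the admissible choices of each of $P,Z,P'$ have total $p$-weight at least $c$. Hence the patterns of a given type have total weight at least $cp(x)^4p(w)^2\ge n^{-2\delta/3}$.

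For large $n$, a pattern has exactly two steps of word length $|w_0|$, namely the displayed $w_0$ and $w_0^{-1}$. They form a positive passage through $G^*$ followed by a negative one, and they determine $U$. The first strand joins cell $x$ to cell $u$, and the second joins $y$ to $v$. Replacing $U$ by $U^{-1}$ gives a \emph{flipped pattern}, which has the same length $\ell_*$ by Proposition~\ref{prop:length}(c). This pairs the patterns with the flipped patterns.

\emph{The cubes.} Divide $[1,n/2]$ into consecutive windows of length $\ell_*$, discarding a remainder. Call a window \emph{occupied} if it is a union of tiles that spell a pattern or a flipped pattern. Flipping occupied windows, periodically, preserves $\Omega_n$ and the set of occupied windows. This partitions $\Omega_n$ into cubes.

Fix a type, and make the following trials under $\PP$. From a tile boundary, go to the first window that begins at least $k_0$ units later, where $u_k\ge c$ for $k\ge k_0$. The conditional probability that this window carries a pattern of the given type is at least $cn^{-2\delta/3}$. Start the next trial at the first tile boundary at or after the end of the window. Outside a negligible event, at least $n/\log^3n$ trials fit into $[1,n/2]$. By Chernoff's bound and Lemma~\ref{lem:mix}(b), outside a $\PP_n$-negligible event each of the at most $q^4$ types occurs at least $n^{1-\delta}$ times.

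It remains to check that occupied windows give switches. Each of the three excursions concerned contains a translate of $\seg P$, $\seg Z$ or $\seg{P'}$. If such an excursion is not solitary, two distinct lifts stay within bounded distance of each other for a length $c\log^2n$. Viewing them from the middle of this stretch, we get
\[
\Delta_{ij}\le Ce^{-c\log^2n}\qquad\text{for some $1\le i\le n$ and $|j-i|\le n/2$.}
\]
Up to an error $Ce^{-cn}$, the quantity $\Delta_{ij}$ is determined by the restriction to an interval of length $0.6n$. So this event is negligible, by Lemmas \ref{lem:mix}(b) and \ref{lem:sep}.

Retain the cubes that contain a tiling which represents a primitive class and avoids all the negligible events above. Proposition~\ref{prop:switch}, applied to that class, completes the proof.
\end{proof}

Since $\PP_n$ is uniform on each cube, it is enough to bound the mean of $e^{itN}$ over a cube. In doing so we may freeze any of the coordinates.

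\subsection{Frequencies away from $0$ and $\pm\pi$}

\begin{lemma}\label{lem:far}
For each $\delta\in(0,1/10)$, the function $\psi_n(t)$ is negligible, uniformly over $t$ with $\operatorname{dist}(t,\pi\Z)\ge n^{\delta-1}$.
\end{lemma}

\begin{proof}
Put $d=\operatorname{dist}(t,\pi\Z)$ and $J=\lceil1/d\rceil$, and work in a cube of Lemma~\ref{lem:supply}. For each $k\le q/4$, choose $J$ switches of type $(4k-3,4k-1;1,3)$ and $J$ switches of type $(4k-2,4k;2,4)$. Freeze all other switches. Let $\eps$ and $\eps'$ be the coordinates of the switches of the first and second kinds, and let $X_k$ and $Y_k$ be their sums over the $k$th groups.

By \eqref{eq:second}, the mixed difference for a switch of the first kind and one of the second kind is $-2$ if they have the same $k$, and $0$ otherwise. So
\[
N=f_1(\eps)+f_2(\eps')-2\sum_kX_kY_k
\]
for some functions $f_1,f_2$. Let $(Y_k')$ be an independent copy of $(Y_k)$. The Cauchy--Schwarz inequality gives
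\[
|\EE e^{itN}|^2\le\EE_\eps\Big|\EE_{\eps'}e^{it(f_2(\eps')-2\sum X_kY_k)}\Big|^2
\le\prod_k\EE\,\big|\cos\big(d(Y_k-Y_k')\big)\big|^J.
\]
With probability at least an absolute constant, $\sqrt J/2\le|Y_k-Y_k'|\le\sqrt J$. Since $d\sqrt J\le\pi/2$, on this event the $J$th power of the cosine is at most $e^{-d^2J^2/8}\le e^{-1/8}$. The product is therefore at most $e^{-cq}$, which is negligible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:high}}

Apply Lemma~\ref{lem:supply} with $\delta=1/20$, and let $\delta'$ be the resulting exponent. By Lemma~\ref{lem:far}, with $\delta'$ in place of $\delta$, we may assume that
\[
t=t'\quad\text{or}\quad t=\pm\pi+t',\qquad\text{where }|t'|\le n^{\delta'-1}.
\]
In a cube, choose $J=\lceil n^{1-\delta}\rceil$ switches of type $(1,4;1,4)$ and freeze the others. In terms of the independent signs $s_k=2\eps_k-1$,
\[
N=\text{constant}+\sum_ka_ks_k+\Theta,\qquad\Theta=\sum_{k<l}a_{kl}s_ks_l.
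\]
By \eqref{eq:second}, $|a_{kl}|\le1/2$, and by \eqref{eq:first}, $a_k=\frac12+\EE B_k$. The chords of every switch of type $(2,3;2,3)$ are counted by $B_k$. Hence $J\le a_k\le n^{1-\delta'}$, and in particular $|t'a_k|\le1$.

Fix an even integer $A$. In the expansion of $\EE\Theta^A$, only terms in which every index occurs at least twice survive. So $\EE\Theta^A\le C_AJ^A$. Replacing $e^{it'\Theta}$ by its Taylor polynomial of degree $A-1$ therefore changes $\EE e^{itN}$ by at most
\[
C_A(|t'|J)^A=O(n^{-A\delta/2}).
\]
The Taylor polynomial is a sum of $O(n^{2A})$ monomials with bounded coefficients, each involving at most $2A$ signs. For each monomial, integrate over the signs that it does not involve.

If $t=t'$, each such sign gives a factor $|\cos ta_k|\le e^{-t^2J^2/2}$. Since $|t|\ge n^{-11/8}$, the product of these factors is at most $\exp(-ct^2J^3)\le\exp(-cn^{1/10})$.

If $t=\pm\pi+t'$, we use the fact that every flip changes $N$ by an odd number, by \eqref{eq:first}. Thus $(-1)^N=\pm\prod_ks_k$, and each such sign gives a factor $|\sin t'a_k|\le\sin1$. The product is at most $e^{-cJ}$.

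In both cases $\psi_n(t)=O(n^{-A\delta/2})$. As $A$ is arbitrary, the proposition follows. \qed

\appendix
\section{Background: Hyperbolic Groups, Semigroups, Probability}

The following standard facts are used in the text.

\medskip\noindent\textbf{(A1)} The Cayley graph of $(\Gamma,S)$ is Gromov hyperbolic, and $g\mapsto go$ is a quasi-isometry onto $\mathcal C$. In a hyperbolic space, a quasi-geodesic stays within bounded distance of a geodesic with the same endpoints, and a path that is geodesic on a sufficiently large local scale is a uniform quasi-geodesic \cite[Chapter III.H]{BH}.

\medskip\noindent\textbf{(A2)} If the axis of $g$ comes within distance $r$ of $o$, then $|x^{-1}gx|=|[g]|$ for some $x$ whose length is bounded in terms of $r$. To see this, join a vertex of minimal displacement to its image under $g$ by a geodesic, and extend periodically. All vertices of the resulting path have minimal displacement, so the path is geodesic on the scale $|[g]|$. If $|[g]|$ is large, then by (A1) the path follows the axis and comes close to $1$. Only finitely many $g$ remain.

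\medskip\noindent\textbf{(A3)} The closed geodesic in a primitive class realizes its self-intersection number, provided that a point with $j$ branches is counted $\binom j2$ times \cite{FHS,CoL}. Equivalently, $N(\alpha)$ is the number of $\Gamma$-orbits of unordered pairs of crossing lifts.

\medskip\noindent\textbf{(A4)} Every finite semigroup $\mathcal S$ contains an idempotent $e$ such that $e\mathcal Se$ is a group; any idempotent of the minimal ideal will do. If a group has a central subgroup of finite index $d$, then $X\mapsto X^d$ is a homomorphism into that subgroup, namely the transfer.

\medskip\noindent\textbf{(A5)} Consider a distribution on the positive integers with mean $\bar\ell$ and an exponential tail, whose support has greatest common divisor $1$. Its generating function $f(z)$ takes the value $1$ only at $z=1$ in some disc of radius greater than $1$, and $f'(1)=\bar\ell$. Hence the renewal probabilities, which are the coefficients of $1/(1-f(z))$, equal $1/\bar\ell+O(e^{-cn})$.

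\medskip\noindent\textbf{(A6)} Esseen's inequality \cite[Chapter XVI]{feller} states that if a distribution has characteristic function $\psi$, then for every $R>0$ its distribution function differs from that of a centered Gaussian of variance $\sigma^2>0$ by at most
\[
C\int_{-R}^R\frac{|\psi(s)-e^{-\sigma^2s^2/2}|}{|s|}\,ds+\frac{C}{\sigma R}.
\]

\end{document}
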